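\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Landau damping with statistically homogeneous random inputs of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the three-dimensional screened Vlasov-Poisson equation, we prove nonlinear Landau damping when the initial perturbation is a statistically homogeneous random field of amplitude $\eps$ with finitely many derivatives. On a torus of any side $1\le L\le\exp(\eps^{-1/20})$, with probability at least $1-\exp(-\eps^{-1/20})$, the density follows the linearized equation and decays at the optimal rate $t^{-3/2}$ for all $t\le L$. This reaches exponentially far beyond the time $\eps^{-1}$ at which plasma echoes obstruct the deterministic theory of non-localized perturbations. The main idea is that the strength of the echoes is controlled by averages of the distribution over planes, and that the square-root cancellation in these averages survives the nonlinear evolution.
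\end{abstract}

\section{Introduction}

We consider the screened Vlasov-Poisson (VP) equation, which describes the ions of a collisionless plasma whose electrons have a linearized Boltzmann response:
\begin{equation}\label{VP}
\partial_t f+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,\quad (1-\Delta)\phi=\rho,\quad \rho=\int f\rd v-\rho_0 .
\end{equation}
Here $x\in\T_L^3=(\R/L\mathbb Z)^3$, $v\in\R^3$, and the constant $\rho_0$ is the spatial average of $\int f\rd v$. The unit of length is the Debye length, so the physical case is $L\gg1$. We identify functions on $\T^3_L$ with periodic functions on $\R^3$. Then $\phi=W*\rho$ with $W(x)=e^{-|x|}/(4\pi|x|)$.

Landau \cite{Lan} found that the electric field of the linearized equation decays near a stable equilibrium $\mu(v)$. Caglioti and Maffei \cite{CM} constructed the first damped nonlinear solutions. For the nonlinear Cauchy problem the obstacle is the plasma echo, and there are two established ways around it. The first is infinite regularity: on a fixed torus, damping holds for small analytic and Gevrey data \cite{MV,BMM}, down to Gevrey-3 \cite{IPWW}. The second is spatial localization: for the screened equation, finitely many derivatives suffice if the perturbation is small in $L^1_x$, both on $\R^3$ \cite{BMM2,HNR} and, for long times, on large tori \cite{HL}. If a perturbation of amplitude $\eps$ has neither property, then chains of echoes can invalidate the linear approximation shortly after the time $\eps^{-1}$. This was proved for the unscreened equation by Bedrossian \cite{Bed}; see also \cite{Zil,Luo}.

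Random inputs were brought into this theory by Shu and Jin \cite{SJ}, who showed that the solutions of \cite{CM} depend smoothly on a random parameter. Ding and Jin \cite{DJ} treated the Cauchy problem. In these works every realization is already covered by a deterministic damping theorem. The standard description of a noisy plasma is different: it is a statistically homogeneous random field that fills the volume, as in quasilinear theory \cite{DP,BB}. Such an input has about $L^3$ independent degrees of freedom. It is not localized, it need not be Gevrey, and for large $L$ its realizations are not covered by the theorems above.

In this work we show that randomness is a third mechanism that suppresses echoes. For homogeneous random inputs with finitely many derivatives, the linear theory remains valid in boxes, and for times, that are exponentially large in a power of $1/\eps$. In particular $L$ may tend to infinity with an amplitude that is only logarithmically small in $L$. To our knowledge this is the first nonlinear Landau damping theorem for such inputs. It is in the spirit of the random data theory of dispersive equations \cite{Bou}, in which typical data behave better than the worst data of the same size.

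The paper is organized as follows. Section 2 states the main result. Section 3 contains the norms, the linear theory, a concentration inequality and the bootstrap assumptions. Section 4 bounds the echo operator. Section 5 uses this bound to estimate higher derivatives and the dependence of the solution on distant parts of the input. Sections 6 and 7 prove the theorem and its corollary, and Section 8 concludes.

\section{Notations and the main result}

\subsection{Notations}

We write $\jp{v}=(1+|v|^2)^{1/2}$ and $\hat u(k)=\int e^{-ik\cdot x}u\rd x$. For a function $u$ periodic in space, $\bar u$ is its spatial average and $\tilde u=u-\bar u$. We fix a large integer $n$, divisible by $4$, and set
\begin{equation}
\|u\|_{C^j_*}=\max_{|\alpha|\le j}\sup_{x,v}\jp v^{3n}|\partial^\alpha_{x,v}u(x,v)|.
\end{equation}
If the supremum is restricted to $x\in A$ we write $C^j_*(A)$.

The letter $C$ denotes \emph{absolute} constants, which may change from line to line. They do not depend on $n$, and we take $n$ large compared with all of them. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $n$, $\mu$ and the number $R_0$ below, but not on $\eps$, $L$ or time.

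\subsection{Our main result}

We take the initial data $f(0,x,v)=\mu(v)+\eps g(x,v)$, where $g$ is a real random field on $\T_L^3\times\R^3$, of class $C^{3n}$. We assume:
\begin{itemize}
\item ({\bf A1}) $\mu$ is a real Schwartz function and satisfies the Penrose condition
\[
\inf_{k\in\R^3}\ \inf_{\mathrm{Re}\,z\ge0}\Big|1+\frac{|k|^2}{1+|k|^2}\int_0^\infty e^{-zt}\,t\,\hat\mu(kt)\rd t\Big|>0 .
\]
\item ({\bf A2}) The law of $g$ is invariant under all translations in $x$.
\item ({\bf A3}) The restrictions of $g$ to $A\times\R^3$ and $A'\times\R^3$ are independent whenever the closed sets $A,A'\subset\T^3_L$ are at distance at least $R_0$.
\item ({\bf A4}) $\E\exp\|g\|_{C^{3n}_*(B(0,1))}\le2$.
\end{itemize}
Maxwellians satisfy ({\bf A1}), see \cite{BMM2}. The other assumptions hold, for example, for a small multiple of $\xi(x)\mu(v)$, where $\xi$ is the convolution of a $C_c^\infty$ function with white noise or with a Poisson point process.

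Let $\rho_{\rm lin}$ be the density for the same initial data when $\nabla\phi\cdot\nabla_vf$ is replaced by $\nabla\phi\cdot\nabla\mu$ in \eqref{VP}.

\begin{theorem}\label{thm}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$. Assume {\rm({\bf A1})--({\bf A4})}. There are $\eps_0,C_0>0$, depending only on $n,\mu,R_0$, such that if
\[
0<\eps\le\eps_0,\qquad 1\le L\le\exp(\eps^{-1/20}),
\]
then with probability at least $1-\exp(-\eps^{-1/20})$ the classical solution of \eqref{VP} exists on $[0,L]$, and for all $0\le t\le L$ and $0\le j\le n-2$,
\begin{align}
\|\nabla^j\rho(t)\|_{L^\infty}+\|\nabla^j\phi(t)\|_{L^\infty}&\le C_0\,\eps^{9/10}\jp t^{-3/2-j},\label{main1}\\
\|\nabla^j(\rho-\rho_{\rm lin})(t)\|_{L^\infty}&\le C_0\,\eps^{3/2}\jp t^{-3/2-j}.\label{main2}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} On the same event, for $0\le t\le t'\le L$,
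\begin{align*}
\|f(t',x+t'v,v)-f(t,x+tv,v)\|_{C^{n-4}_*}&\lesssim\eps^{9/10}\jp t^{-1/2},\\
\|\bar f(t')-\bar f(t)\|_{L^\infty}&\lesssim\eps^{17/10}\jp t^{-3}.
\end{align*}
{\rm(ii)} Suppose in addition that $g=\xi(x)g_0(v)$, where $\int g_0\ne0$ and $\xi$ is a centered Gaussian field whose covariance is the periodization of some $\Gamma\in C_c^\infty(\R^3)$ with $\int\Gamma>0$. There is $c=c(n,\mu,g_0,\Gamma)>0$ such that for $\eps\le c$, $1\le t\le cL$ and every $x$,
\[
\PP\big(|\rho(t,x)|\ge c\,\eps t^{-3/2}\big)\ge1/2 .
\]
\end{corollary}

Thus the electric field decays like $t^{-5/2}$, the distribution approaches a free transport solution, and the heating of the averaged distribution dies out like $t^{-3}$. By (ii), the power $t^{-3/2}$ is optimal, and the error in \eqref{main2} is smaller than the typical size of $\rho$. For comparison, the large-box theorem of He and Luo \cite{HL} gives faster decay and a longer time interval, but it assumes smallness in $L^1_x\cap L^2_x$. For our data this means $\eps\lesssim L^{-3}$, whereas Theorem \ref{thm} needs $\eps\le(\log L)^{-20}$.

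The proof is a bootstrap for the profile $f(t,x+tv,v)-\mu(v)$. It rests on three facts.
\begin{enumerate}
\item The amplification by echoes at time $t$ is at most $t\log t$ times the largest average of the $x$-gradient of the profile over a plane disc of radius $t$. For a plane wave this average has size $\eps$. For a random field in three dimensions it has size about $\eps/t$.
\item While these averages are that small, the equation linearized at the solution has polynomially bounded growth. This implies that the solution at $(t,x)$ depends essentially only on the input in a ball of radius slightly larger than $t$.
\item This locality and the statistical homogeneity force square-root cancellation in the nonlinear term at all larger scales. This restores the bound on the averages.
\end{enumerate}
The first fact refines the observation of \cite{BMM2} that strong echoes involve collinear frequencies. It can be viewed as a long-time version of the smoothing estimate of Han-Kwan and Rousset \cite{HR}, from whom we also take the straightening of characteristics. The linear estimates are variants of those in \cite{HNR}, and Lemma \ref{lem_smooth} is a paralinearization in the sense of Bony \cite{Bony}. Combining a sensitivity estimate with concentration is a familiar strategy in stochastic homogenization \cite{GO}.

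\section{Preliminaries}

In Sections 3--6 we shift time, so that \emph{the initial time is $t=1$}. Always $1\le\tau\le L+1$. We put
\[
h(t,y,v)=f(t,y+tv,v)-\mu(v),\qquad\Phi(t,y,v)=\phi(t,y+tv).
\]
Then $h(1,y,v)=\eps g(y+v,v)$, and with $\{\Phi,h\}=\nabla_y\Phi\cdot\nabla_vh-\nabla_v\Phi\cdot\nabla_yh$,
\begin{equation}\label{heq}
\partial_th=\{\Phi,\mu+h\},\qquad\rho(t,x)=\int\tilde h(t,x-tv,v)\rd v .
\end{equation}
Since $\nabla W\in L^1$, the usual iteration along characteristics gives a unique local solution with $h$ bounded in $C^{3n}_*$. It depends continuously on the data in lower norms, and it continues as long as $\nabla\phi$ and $\nabla^2\phi$ stay bounded. We will use the identity
\begin{equation}\label{gal}
(t\nabla_x)^\alpha\int u(x-tv,v)\rd v=\int(\partial_v^\alpha u)(x-tv,v)\rd v .
\end{equation}

Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\kappa\in2^{\mathbb Z}$ let $\Delta_\kappa=\chi(|\nabla|/\kappa)-\chi(2|\nabla|/\kappa)$. We measure periodic densities of mean zero by
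\[
\|\varrho\|_{n,\tau}=\sup_{1\le t\le\tau}\sup_\kappa\kappa^{-3/2}\jp{\kappa t}^{n}\|\Delta_\kappa\varrho(t)\|_{L^\infty}.
\]
Summing over $\kappa$ gives
\begin{equation}\label{sumk}
\|\nabla^j\varrho(t)\|_{L^\infty}\lesssim t^{-3/2-j}\|\varrho\|_{n,\tau},\qquad 0\le j\le n-2 .
\end{equation}

\subsection{Norms measuring square-root cancellation}

Let $P\subset\R^3$ be an affine subspace of dimension $m\in\{2,3\}$. For a bounded continuous function $u$, let $S^P_ru=\chi(r|\nabla_P|)(u|_P)$, which is an average of $u$ along $P$ at scale $r$. Define
\[
|u|_{m,R}=\sup_{\dim P=m}\ \sup_{0<r\le R}r^{m/2}\|S^P_ru\|_{L^\infty(P)},
\]
and, for functions of $(y,v)$,
\[
\tn u=\max_{m=2,3}\ \sup_v\jp v^n|u(\cdot,v)|_{m,2L}.
\]
An \emph{$r$-bump} is a function $\psi$ supported in a ball of radius $10r$ with $|\nabla^j\psi|\le r^{-j}$ for $0\le j\le2$.

\begin{lemma}\label{lem_norm}
The norm $|u|_{m,R}$ is comparable to the supremum of $r^{-m/2}|\int_Pu\psi|$ over all $P$ of dimension $m$, all $r\le R$ and all $r$-bumps $\psi$. Moreover
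\[
|u|_{m,R}\lesssim R^{m/2}\|u\|_{L^\infty},\qquad|au|_{m,R}\lesssim|u|_{m,R}\sum_{j\le2}R^j\|\nabla^ja\|_{L^\infty},
\]
and $|\bar u|\le R^{-m/2}|u|_{m,R}$ if $u$ is periodic.
\end{lemma}
\begin{proof}
The kernel of $S^P_r$ is $r^{-m}$ times a rapidly convergent series of $r$-bumps, which gives one inequality. For the other, write $u|_P=S^P_ru+\sum_{l\ge1}(S^P_{2^{-l}r}-S^P_{2^{1-l}r})u$. The $l$-th term has size $O((2^{-l}r)^{-m/2}|u|_{m,R})$ and frequency about $2^l/r$. Two integrations by parts against $\psi$ gain $4^{-l}$, and the sum converges because $m/2<2$. The two displayed bounds follow from this characterization. Finally, $\bar u$ is the average of $S_r^{P+z}u(y+z)$ over $z\in\T^3_L$.
\end{proof}

\subsection{The linear resolvent}

For a vector-valued amplitude $b(s,t,x',v)$, define
\begin{equation}
T[b]\varrho(t,x)=\int_1^t\!\!\int(\nabla W*\varrho)(s,x')\cdot b(s,t,x',v)\Big|_{x'=x-(t-s)v}\rd v\rd s .
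\end{equation}
The operator $T[\nabla\mu]$ is the causal space-time convolution with the kernel $K$ given by $\hat K(t,k)=-\hat W(k)|k|^2t\hat\mu(kt)$. We write $\cR=(1-T[\nabla\mu])^{-1}=1+G*$. Then
\begin{equation}\label{rholin}
\rho_{\rm lin}=\cR\int\tilde h(1,x-tv,v)\rd v .
\end{equation}
For $x_0\in\R^3$ we also use the local norm
\[
\|\varrho\|_{\cX}=\|t^{-B}\varpi\varrho\|_{L^2([1,\tau]\times\R^3)},\qquad\varpi(x)=\jp{(x-x_0)/\tau}^{-n/2}.
\]
Here $B>0$ is an absolute constant, fixed in Lemma \ref{lem_main}. All estimates are uniform in $x_0$.

\begin{lemma}\label{lem_res}
For every $j$ and $t\ge0$,
\begin{equation}\label{Gk}
|\Delta_\kappa G(t,x)|\lesssim_j\jp\kappa^{-2}\kappa^4\jp{\kappa t}^{-j}\jp{\kappa x}^{-j}.
\end{equation}
The operator $\cR$ has norm $O(1)$ for $\|\cdot\|_{n,\tau}$. It has norm $O(\log2\tau)$ on $\cX$ and on $L^\infty([1,\tau]\times\R^3)$.
\end{lemma}
\begin{proof}
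By ({\bf A1}) and the Paley-Wiener theorem for Volterra equations, $\hat G(\cdot,k)$ is integrable on $[0,\infty)$. Its Fourier transform in time is $-\hat W\mathcal L/(1+\hat W\mathcal L)$, where
\[
\mathcal L(\omega,k)=\int_0^\infty e^{-i\omega t}|k|^2t\hat\mu(kt)\rd t .
\]
The function $\mathcal L$ is homogeneous of degree zero. For $|k|\sim1$, it and all its derivatives are $O(\jp\omega^{-2})$, by two integrations by parts. Hence the symbol of $\Delta_\kappa G$, evaluated at $(\kappa\omega,\kappa k)$, is $O(\jp\kappa^{-2}\jp\omega^{-2})$ together with all its derivatives in $(\omega,k)$. This gives \eqref{Gk}. The bound for $\|\cdot\|_{n,\tau}$ follows from
\begin{equation}\label{conv}
\int_0^t\kappa\jp{\kappa(t-s)}^{-n}\jp{\kappa s}^{-n}\rd s\lesssim\jp{\kappa t}^{-n}.
\end{equation}

Since $t^{-B}$ is decreasing, the remaining claims follow from
\[
\int_0^\tau\!\!\int(1+|x|/\tau)^n|G|\rd x\rd t\lesssim\log2\tau .
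\]
Take a dyadic $\kappa_0\sim1/\tau$. By \eqref{Gk}, the pieces with $\kappa>\kappa_0$ contribute $O(\log2\tau)$. The rest of $G$ is $\chi(|\nabla|/\kappa_0)\sum_{l\ge1}K_0^{*l}$, where $K_0=\chi(|\nabla|/2\kappa_0)K$. For $t\le\tau$ the functions $\tau\hat K_0(t,\cdot/\tau)$ are bounded in $C_c^\infty$, so $\int(1+|x|/\tau)^n|K_0(t,x)|\rd x\lesssim1/\tau$. The weight is submultiplicative. Therefore the Volterra series converges on $[0,\tau]$ and contributes $O(1)$.
\end{proof}

\subsection{A concentration inequality}

We will control the solution only on a set of good inputs. The following inequality needs no information outside that set. Below, ``$g=g'$ on a ball'' means for all $x$ in the ball and all $v$.

\begin{lemma}\label{lem_conc}
Let $\Omega$ be a translation invariant measurable set of inputs. For $g\in\Omega$, let $u(\cdot\,;g)$ be a continuous periodic function, uniformly bounded and measurable in $g$, such that $g\mapsto u$ commutes with translations. Let $m\in\{2,3\}$, $1\le s\le2L$ and $D_0\ge s$. Assume that for all $g,g'\in\Omega$ we have $|u|_{m,s}\le M$ and
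\[
|u(y;g)-u(y;g')|\le Ms^{-m/2}(D_0/D)^4\quad\text{if $g=g'$ on $B(y,D)$, $D\ge D_0$}.
\]
Then for all $p\ge2$, $0<r\le2L$, $P$ of dimension $m$ and $y\in P$,
\[
\big\|\one_\Omega\,r^{m/2}S^P_r\tilde u(y)\big\|_{L^p(\PP)}\lesssim\sqrt p\,M(D_0/s)^3 .
\]
\end{lemma}
\begin{proof}
For $r\le s$ this holds pointwise, by Lemma \ref{lem_norm}. Let $r>s$ and $\PP(\Omega)>0$. Let $Z=\int_Pu\psi$ for an $r$-bump $\psi$. A partition of unity gives $Z=\sum_iZ_i$ with $O((r/s)^m)$ terms, where each $Z_i$ is the integral of $u$ against a bounded multiple of an $s$-bump. The centers $y_i$ of these bumps are $s$-separated, and $|Z_i|\lesssim Ms^{m/2}$.

For $l\ge0$, let $Z_{i,l}$ be the conditional expectation of $Z_i$, under $\PP(\cdot\,|\,\Omega)$, given the restriction of $g$ to $B_{i,l}=B(y_i,20\cdot2^lD_0)$. By the locality assumption, $|Z_i-Z_{i,l}|\lesssim Ms^{m/2}2^{-4l}$ almost surely on $\Omega$. Put $Z_{i,-1}=0$ and $U_{i,l}=Z_{i,l}-Z_{i,l-1}$. This is a function of the restriction of $g$ to $B_{i,l}$. We truncate it, without changing it almost everywhere on $\Omega$, so that $|U_{i,l}|\lesssim Ms^{m/2}2^{-4l}$ for \emph{all} inputs. Then $Z'=\sum_{i,l}U_{i,l}$ equals $Z$ almost surely on $\Omega$.

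Since $r\le2L$, each $B_{i,l}$ is within distance $R_0$, in the torus, of $O((2^lD_0/s)^3)$ balls $B_{i',l}$. So for fixed $l$ the variables $U_{i,l}$ split into that many families, each of which is independent under $\PP$ by ({\bf A3}). Hoeffding's inequality \cite{Hoe} gives $\|\sum(U_i-\E U_i)\|_{L^p}\le C\sqrt p\,(\sum\|U_i\|_\infty^2)^{1/2}$ for independent $U_i$. Hence
\[
\|Z'-\E Z'\|_{L^p}\lesssim\sqrt p\,Mr^{m/2}\sum_{l\ge0}(2^lD_0/s)^32^{-4l}\lesssim\sqrt p\,Mr^{m/2}(D_0/s)^3 .
\]
By Jensen's inequality under $\PP(\cdot\,|\,\Omega)$, we have $\|\one_\Omega(Z-\E[Z\,|\,\Omega])\|_{L^p}\le2\|Z'-\E Z'\|_{L^p}$.

By ({\bf A2}) and the invariance of $\Omega$, the number $u_0=\E[u(y)\,|\,\Omega]$ does not depend on $y$. Expanding the kernel of $S_r^P$ in bumps, we obtain the claim with $u-u_0$ in place of $\tilde u$. Averaging over the translates of $(P,y)$ gives the same bound for $r^{m/2}(\bar u-u_0)$, and the lemma follows.
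\end{proof}

\subsection{The bootstrap assumptions}

From now on
\[
p=10\eps^{-1/20},\qquad\delta=\eps^{9/10},\qquad\delta_1=\eps^{4/5}.
\]
For small $\eps$ we have
\begin{equation}\label{small}
\eps p\le\delta,\qquad\log(L/\eps)\le p,\qquad\delta_1(\log2\tau)^2\lesssim\eps^{7/10}.
\end{equation}
Let $\Omega_\tau$ be the set of inputs $g$ for which the solution exists on $[1,\tau]$ and
\begin{itemize}
\item ({\bf B0}) $\|g\|_{C^{3n}_*}\le p$,
\item ({\bf B1}) $\|\rho\|_{n,\tau}\le\delta$,
\item ({\bf B2}) $\tn{\partial^\alpha\tilde h(t)}\le\delta_1$ for $|\alpha|\le n-3$ and $1\le t\le\tau$.
\end{itemize}
These sets are translation invariant and decrease with $\tau$. They are measurable by continuous dependence on the data.

We call a potential $\phi'$ \emph{admissible} if
\begin{equation}\label{adm}
t^j\|\nabla^j\phi'(t)\|_{L^\infty}\lesssim\delta t^{-3/2},\qquad0\le j\le n-2,\quad1\le t\le\tau .
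\end{equation}
On $\Omega_\tau$ the potential $\phi$ is admissible, by \eqref{sumk}. So the derivatives of $\Phi$ of order at most $n-2$ are $O(\delta t^{-3/2})$, and each $y$-derivative among them gains a further factor $1/t$.

\begin{lemma}\label{lem_tame}
On $\Omega_\tau$, for $t\le\tau$ and $j\le5n/4$,
\[
\|h(t)\|_{C^j_*}\lesssim\delta+\int_1^t\|\Phi(s)\|_{C^{j+1}}\rd s .
\]
In particular $\|h(t)\|_{C^{n-3}_*}\lesssim\delta$.
\end{lemma}
\begin{proof}
Differentiate \eqref{heq} at most $j$ times and integrate along characteristics, on which $v$ changes by $O(\delta)$. The terms containing $\mu$ are bounded by $\|\Phi\|_{C^{j+1}}$. The other terms are $\partial^\gamma\Phi\,\partial^\beta h$ with $|\beta|\le j$, $|\gamma|\le j+1$ and $|\beta|+|\gamma|\le j+2$. Those with $|\gamma|\le n-2$ have integrable coefficients and are handled by Gronwall's inequality. This proves the case $j\le n-3$. In the remaining terms $|\beta|\le n/4+3$, so that case bounds $\partial^\beta h$.
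\end{proof}

\section{Estimates for the echo operator}

This section and the next are deterministic. We fix $g\in\Omega_\tau$.

\subsection{The difference of two solutions}

\begin{lemma}\label{lem_diff}
Let $f'$ solve the Vlasov equation with an admissible potential $\phi'$, and suppose that $\nabla(\phi-\phi')=\nabla W*\varrho$. Then
\begin{equation}\label{diff}
\int(f-f')\rd v=e+T[b]\varrho,\qquad b=J\,(\nabla_vf)(s,x',v+w).
\end{equation}
Here $e$ is the density obtained by transporting $(f-f')(1)$ with the flow of $\phi'$. The functions $w,J$ of $(s,t,x',v)$ satisfy
\begin{equation}\label{wJ}
\big|(s\nabla_{x'},\nabla_v)^\alpha(s\partial_t)^i(w,J-1)\big|\lesssim\delta s^{-3/2},\qquad|\alpha|\le n-5,\quad i\le1,
\end{equation}
and
\begin{equation}\label{bsup}
|(s\nabla_{x'}+\nabla_v)^\alpha b|\lesssim\tau\jp v^{-3n},\qquad|\alpha|\le n-5 .
\end{equation}
\end{lemma}
\begin{proof}
The characteristic of $\phi'$ that starts from $(x',v)$ at time $s$ is $X(t)=x'+(t-s)\Theta$, where
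\begin{align*}
\Theta&=v-\int_s^t\frac{t-t'}{t-s}\nabla\phi'(t',X(t'))\rd t',\\
\partial_t\Theta&=-\int_s^t\frac{t'-s}{(t-s)^2}\nabla\phi'(t',X(t'))\rd t'.
\end{align*}
By \eqref{adm}, the function $Y\mapsto\nabla\phi'(t,tY)$ has $C^{n-3}$ norm $O(\delta t^{-5/2})$. By Gronwall's inequality and induction, the derivatives of $X(t)/t$ with respect to $(x'/s,v)$, of orders $1$ to $n-3$, are bounded. So $\Theta-v$ and $s\partial_t\Theta$ are $O(\delta s^{-3/2})$ together with $n-3$ such derivatives. Hence $v\mapsto\Theta$ is a diffeomorphism. We write its inverse as $v+w$ and put $J=\det(I+\nabla_vw)$. This gives \eqref{wJ}.

The function $f-f'$ solves the Vlasov equation for $\phi'$ with source $\nabla(\phi-\phi')\cdot\nabla_vf$. Test Duhamel's formula against a function of $x$, and take $\Theta$ as the new velocity variable. This gives \eqref{diff}. Finally,
\[
b=J\,\nabla\mu(v+w)+J\,\big((\nabla_v-s\nabla_y)h\big)(s,x'-sv-sw,v+w),
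\]
and $s\nabla_{x'}+\nabla_v$ annihilates $x'-sv$. So \eqref{bsup} follows from \eqref{wJ} and Lemma \ref{lem_tame}.
\end{proof}

\subsection{Echoes are controlled by averages over planes}

The amplitude $b$ contains $s\nabla_yh$, which grows linearly in time and is responsible for the echoes. The next lemma shows that only its averages over planes matter. For $1\le\sigma\le\sigma'\le\tau$ let $I=[\sigma,2\sigma]\cap[1,\tau]$ and $I'=[\sigma',2\sigma']\cap[1,\tau]$.

\begin{lemma}\label{lem_echo}
Let $b=c(s,t,x',v)\,H(s,x'-sv,v)$. Assume that
\[
|\nabla_v^a(s\nabla_{x'})^i(s\partial_t)^jc|\lesssim1\qquad(a\le20,\ \ i,j\le1,\ \ s\in I,\ \ s\le t\le\tau),
\]
and that for all $v$ and $|\alpha|\le10$,
\begin{equation}\label{Hhyp}
\sup_{s\in I}|\partial^\alpha H(s,\cdot,v)|_{2,\sigma}+\int_I|\partial^\alpha\partial_sH(s,\cdot,v)|_{2,\sigma}\rd s\le A\sigma\jp v^{-n}.
\end{equation}
Then
\[
\|\varpi\one_{I'}T[b](\one_I\varrho)\|_{L^2_{t,x}}\lesssim A(\sigma'/\sigma)^C\log(2\sigma)\,\|\varpi\one_I\varrho\|_{L^2_{t,x}}.
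\]
\end{lemma}
\begin{proof}
\emph{Step 1: a model operator.} Suppose that $H$ satisfies \eqref{Hhyp}, and is supported where $|y|\lesssim\sigma$ and $v$ lies in a ball of radius $O(1)$. Put
\[
F(t,x)=\int_{s\in I,\,s<t}\int u(s,x-(t-s)v)\cdot H(s,x-tv,v)\rd v\rd s .
\]
We claim that
\begin{equation}\label{model}
\|F\|_{L^2(I'\times\R^3)}\lesssim A'\,\frac{\sigma'}\sigma\log(2\sigma)\,\|(\sigma^{-1}+|\nabla|)^{-1}u\|_{L^2(I\times\R^3)},
\end{equation}
where $A'$ is the maximum of $A\jp v^{-n}$ on the support of $H$.

We have
\[
\hat F(t,k)=(2\pi)^{-3}\iint\hat u(s,l)\cdot\hat H(s,k-l,kt-ls)\rd l\rd s .
\]
Set $\eta=kt$ and $\zeta=kt-ls$. Define $U$ by $\hat u(s,l)=(\sigma^{-1}+|l|)U(s,ls)$. Then
\begin{equation}\label{Fhat}
\hat F(t,\eta/t)=(2\pi)^{-3}\int\cK_{\eta,\zeta}\Big[s^{-3}\Big(\frac1\sigma+\frac{|\eta-\zeta|}s\Big)U(s,\eta-\zeta)\Big](t)\rd\zeta,
\end{equation}
where $\cK_{\eta,\zeta}:L^2(I)\to L^2(I')$ has the kernel
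\[
\one_{s<t}\,\hat H\Big(s,\frac\eta t-\frac\eta s+\frac\zeta s,\zeta\Big)=\one_{s<t}\,\hat R_s\Big(\frac{|\eta|}t-\frac{|\eta|}s\Big).
\]
Here $R_s$ is the following function of one real variable:
\[
R_s(z)=\int_{\{y\cdot\eta=z|\eta|\}}\int H(s,y,v)\,e^{-i\zeta\cdot(v+y/s)}\rd v\rd S(y).
\]
It is supported in $|z|\lesssim\sigma$. Integrate by parts nine times in $v$, and apply Lemma \ref{lem_norm} on the plane. The factor $e^{-i\zeta\cdot y/s}$ costs $\jp\zeta^2$ as a $\sigma$-bump, and one more power of $\jp\zeta$ for each of $\partial_z$ and $\sigma\partial_s$. Therefore
\begin{equation}\label{Rs}
\sup_{s\in I}\|R_s\|_{C^1}+\int_I\|\partial_sR_s\|_{C^1}\rd s\lesssim A'\sigma^2\jp\zeta^{-5}.
\end{equation}

We now show that
\begin{equation}\label{Knorm}
\|\cK_{\eta,\zeta}\|\lesssim A'\sigma^3\sigma'\log(2\sigma)\jp\eta^{-1}\jp\zeta^{-5}.
\end{equation}
For $|\eta|\le1$ this follows from $|\hat R_s|\lesssim A'\sigma^3\jp\zeta^{-5}$. Let $|\eta|\ge1$. Writing $R_s=R_\sigma+\int_I\one_{s'<s}\partial_{s'}R_{s'}\rd s'$, we may replace $R_s$ by a fixed function $R$, provided our bound is linear in $\|R\|_{C^1}$. Change variables to $a=|\eta|/t$ and $a'=|\eta|/s$. This contributes a factor $O(\sigma\sigma'/|\eta|)$ to the norm, and leaves the convolution operator with kernel $\one_{a<a'}\hat R(a-a')$. Up to reflection, its multiplier is a linear combination of $R$ and the Hilbert transform of $R$. Since $R$ is supported in an interval of length $O(\sigma)$, both are $O(\log(2\sigma)\|R\|_{C^1})$. With \eqref{Rs} this gives \eqref{Knorm}.

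The factor multiplying $U$ in \eqref{Fhat} is $O(\sigma^{-4}\jp\eta\jp\zeta)$, and $\jp\zeta^{-4}$ is integrable. Apply Young's inequality in $\eta$. Returning to the variables $k$ and $l$ gives a factor $O((\sigma/\sigma')^{3/2})$, and Plancherel's theorem proves \eqref{model}. By translation, \eqref{model} also holds if $H$ is supported where $|y-y_0|\lesssim\sigma$, for any $y_0$.

\emph{Step 2: localization.} Let $\varphi=W*\varrho$, so that $\|\varpi\varphi(s)\|_{L^2}\lesssim\|\varpi\varrho(s)\|_{L^2}$. Insert smooth partitions of unity, in $x'$ over cubes $Q$ of side $\sigma$, and in $v$ over unit cubes centered at $\nu\in\mathbb Z^3$. For a given pair $(Q,\nu)$, the point $y=x'-sv$ stays in a ball of radius $O(\sigma\jp\nu)$. So we may cut $H$ into $O(\jp\nu^3)$ pieces as in Step 1, with $A'\lesssim A\jp\nu^{-n}$.

Cut off $c$ near $v=\nu$ and expand it in a Fourier series $\sum_qc_q(s,t,x')e^{iq\cdot v}$. The coefficients gain $\jp q^{-20}$. The exponential is absorbed into $H$ at a cost $\jp q^{10}$. Next write
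\[
c_q(s,t,x')=c_q(s,s,x')+\int_\sigma^{2\sigma'}\one_{t'<t}\,\one_{s<t'}\,\partial_tc_q(s,t',x')\rd t'.
\]
At a total cost $O(\sigma'/\sigma)$, this reduces $c$ to a bounded function of $t$ times a function $a(s,x')$ with $|a|+\sigma|\nabla a|\lesssim1$. We include the cutoff to $Q$ in $a$. For $u=a\nabla\varphi=\nabla(a\varphi)-\varphi\nabla a$, the last norm in \eqref{model} is $O(\|\varphi\|_{L^2(I\times2Q)})$.

Thus the piece $(Q,\nu)$ has $L^2$ norm
\[
O\big(A\jp\nu^{3-n}(\sigma'/\sigma)^2\log(2\sigma)\|\varphi\|_{L^2(I\times2Q)}\big).
\]
It is supported within distance $O(\sigma'\jp\nu)$ of $Q$. For fixed $\nu$ these supports have overlap $O((\sigma'\jp\nu/\sigma)^3)$. On each of them $\varpi$ varies by a factor $O(\jp\nu^{n/2})$, because $\sigma'\le\tau$. Summing the squares over $Q$, and then summing over $\nu$, finishes the proof.
\end{proof}

\subsection{Smallness of the echo operator}

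\begin{lemma}\label{lem_main}
If $B$ is a large enough absolute constant, then for the amplitude $b$ of Lemma \ref{lem_diff},
\[
\|T[b-\nabla\mu]\|_{\cX\to\cX}\lesssim\delta_1\log2\tau .
\]
\end{lemma}
\begin{proof}
Expand $\nabla_v(f-\mu)(s,x',v+w)$ in $w$ by Taylor's formula. This gives
\[
b-\nabla\mu(v)=\sum_{|\gamma|\le3}\frac{J(sw)^\gamma}{\gamma!}H_\gamma(s,x'-sv,v)+b_1,
\]
where $H_\gamma=(s^{-1}\nabla_v-\nabla_y)^\gamma(\nabla_v-s\nabla_y)h$. The term $b_1$ is the sum of $J\nabla\mu(v+w)-\nabla\mu(v)$ and a remainder of size $O(|w|^4s^5\delta\jp v^{-3n})$. By \eqref{wJ}, $|b_1|\lesssim\delta s^{-1}\jp v^{-3n}$. By Minkowski's inequality and $\nabla W\in L^1$ (with exponential decay), $T[b_1]$ satisfies the conclusion of Lemma \ref{lem_echo} with $A=\delta$.

The coefficients $J(sw)^\gamma$ satisfy the assumption on $c$, by \eqref{wJ}. We check \eqref{Hhyp} with $A\lesssim\delta_1$. It suffices to do this for $\nabla_vh$ and $s\nabla_yh$, with up to $13$ further derivatives, which we omit from the notation.

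For $\nabla_vh$ we use $|u|_{2,\sigma}\lesssim\sigma\|u\|_{L^\infty}$, together with Lemma \ref{lem_tame} and $\|\partial_sh\|_{C^{n-4}_*}\lesssim\delta s^{-3/2}$. For $s\nabla_yh=s\nabla_y\tilde h$, assumption ({\bf B2}) gives $|\nabla_yh|_{2,\sigma}\le\delta_1\jp v^{-n}$. Moreover
\[
\partial_s\nabla_yh=\{\nabla_y\Phi,\mu+h\}+\{\Phi,\nabla_y\tilde h\}.
\]
The first bracket is $O(\delta s^{-5/2}\jp v^{-n})$ pointwise. To the second we apply the product estimate of Lemma \ref{lem_norm} and ({\bf B2}). Hence $|\partial_s\nabla_yh|_{2,\sigma}\lesssim\delta\sigma^{-3/2}\jp v^{-n}$, and \eqref{Hhyp} holds.

By Lemma \ref{lem_echo}, the block of $T[b-\nabla\mu]$ from $I$ to $I'$ has norm $O(\delta_1(\sigma/\sigma')^{B-C}\log2\tau)$ in $\cX$. We choose $B=C+1$ and sum over dyadic $\sigma\le\sigma'$ by Schur's test.
\end{proof}

\section{Higher derivatives and dependence on the input}

\subsection{A gain of regularity}

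The nonlinear term loses derivatives. We recover them from the equation. It is essential that the power of $\tau$ in the next lemma does not depend on $n$.

\begin{lemma}\label{lem_smooth}
On $\Omega_\tau$ we have $\tau^j\|\nabla^j\phi(\tau)\|_{L^\infty}\lesssim\tau^C$ for $j\le5n/4+1$, and $\|h(\tau)\|_{C_*^{5n/4}}\lesssim\tau^C$.
\end{lemma}
\begin{proof}
For dyadic $\lambda\ge1$ define the time-dependent multipliers
\[
\Pi_\lambda=\chi(t|\nabla|/\lambda)-\chi(2t|\nabla|/\lambda),\quad\Pi'=\sum_{|i|\le3}\Pi_{2^i\lambda},\quad\Pi''=\sum_{|i|\le6}\Pi_{2^i\lambda}.
\]
They are uniformly bounded on $\cX$ and on $L^\infty=L^\infty([1,\tau]\times\R^3)$. It suffices to prove
\begin{equation}\label{gain}
\|\Pi_\lambda\rho\|_{L^\infty}\lesssim\tau^C\lambda^{C-3n/2}.
\end{equation}
Indeed, summing over $\lambda$ gives the first claim, and then Lemma \ref{lem_tame} gives the second. We may assume that $\lambda$ exceeds a large absolute constant.

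Let $\phi'=\chi(t|\nabla|/\sqrt\lambda)\phi$, which is admissible. Let $f'$ solve the Vlasov equation for $\phi'$ with $f'(1)=f(1)$, and let $\rho'=\int f'\rd v-\rho_0$. In the variables $(y,v)$, the $j$-th derivatives of the vector field generated by $\phi'$ are $O(\delta t^{-3/2}\lambda^{(j-1)/2})$ for $1\le j\le3n$, by Bernstein's inequality. So the $j$-th derivatives of its flow are $O(\lambda^{(j-1)/2})$. Hence the profile of $f'$ has $C^{3n}_*$ norm $O(\lambda^{3n/2})$, and \eqref{gal} gives
\begin{equation}\label{e0}
\|\Pi'\rho'\|_{L^\infty}\lesssim\lambda^{-3n/2}.
\end{equation}
Put $\varrho=(1-\chi(t|\nabla|/\sqrt\lambda))\rho$. By ({\bf B1}), $\|\varrho\|_{L^\infty}\lesssim\lambda^{1-n/2}$. By Lemma \ref{lem_diff}, $\rho-\rho'=T[b]\varrho$. With $T_1=T[b-\nabla\mu]$, this says that
\begin{equation}\label{e1}
\varrho=\cR\big(T_1\varrho+\rho'-\chi(t|\nabla|/\sqrt\lambda)\rho\big).
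\end{equation}

We claim that, as operators on $L^\infty$,
\begin{equation}\label{e2}
\|\Pi_\lambda\cR(1-\Pi')\|\lesssim\lambda^{-2n},\qquad\|\Pi'T_1(1-\Pi'')\|\lesssim\tau^C\lambda^{5-n}.
\end{equation}
The product of $\Pi_\lambda$ at time $t$ and $1-\Pi'$ at time $s\le t$ vanishes unless $s\le t/4$. In that case $\kappa(t-s)\gtrsim\lambda$ for $\kappa\sim\lambda/t$, and \eqref{Gk} gives the first bound.

For the second, write $\Pi'F(t,x)=\int\lambda^3\psi(\lambda z)F(t,x-tz)\rd z$ with $\psi$ Schwartz. Let $u=\nabla W*(1-\Pi'')F$. After the substitution $v\to v-z$, the function $\Pi'T_1(1-\Pi'')F$ at $(t,x)$ equals
\[
\int_1^t\!\!\iint\lambda^3\psi(\lambda z)\,u(s,x'-sz)\cdot(b-\nabla\mu)(s,t,x'-sz,v-z)\rd z\rd v\rd s,
\]
where $x'=x-(t-s)v$. For every $\alpha$ we have $\int z^\alpha\psi(\lambda z)u(s,x'-sz)\rd z=0$, because the Fourier supports are disjoint. So we may subtract from the last factor its Taylor polynomial in $z$ of degree $n-6$. By \eqref{bsup}, the remainder is $O(\tau|z|^{n-5}\jp z^4\jp v^{-4})$. This proves \eqref{e2}.

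The multipliers $\Pi_\lambda,\Pi',\Pi''$ all annihilate $\chi(t|\nabla|/\sqrt\lambda)$. Therefore \eqref{e0}--\eqref{e2} give
\begin{equation}\label{e3}
\Pi_\lambda\rho=\Pi_\lambda\cR\,\Pi'T_1\Pi''\rho+O_{L^\infty}(\tau^C\lambda^{C-3n/2}).
\end{equation}
Let $a_\lambda=\sup_{x_0}\|\Pi_\lambda\rho\|_\cX$. Then $a_\lambda\lesssim\tau^C$ for all $\lambda$. By Lemmas \ref{lem_res} and \ref{lem_main} and by \eqref{small}, for large $\lambda$,
\[
a_\lambda\lesssim\eps^{7/10}\sum_{|i|\le6}a_{2^i\lambda}+\tau^C\lambda^{C-3n/2}.
\]
Multiply by $\min(\lambda,\lambda_1)^{3n/2-C}$ and take the supremum over $\lambda$. For small $\eps$ the sum is absorbed by the left side. Letting $\lambda_1\to\infty$, we get $a_\lambda\lesssim\tau^C\lambda^{C-3n/2}$.

Finally, Bernstein's inequality gives
\[
|\nabla W*\Pi''\rho(s,x)|\lesssim\lambda^{3/2}\varpi(x)^{-1}\|\varpi\Pi''\rho(s)\|_{L^2}.
\]
With \eqref{bsup} for $\alpha=0$, this yields $|T_1\Pi''\rho(t,x_0)|\lesssim\tau^C\lambda^{3/2}\sum_{|i|\le6}a_{2^i\lambda}$. Since $x_0$ is arbitrary, \eqref{e3} proves \eqref{gain}.
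\end{proof}

We will use the interpolation inequality $\|u\|_{C^j}\lesssim\|u\|_{C^i}^{1-\theta}\|u\|_{C^l}^\theta$ on unit balls, where $i\le j\le l$ and $\theta=(j-i)/(l-i)$.

\begin{lemma}\label{lem_int}
On $\Omega_\tau$, for $j\le n+3$, $|\beta|\le n+1$ and $m=2,3$,
\begin{align*}
\tau^j\|\nabla^j\phi(\tau)\|_{L^\infty}&\lesssim(\tau/\eps)^{C/n}\delta\tau^{-3/2},\\
\|h(\tau)\|_{C_*^{n+2}}&\lesssim\eps^{-C/n}\delta,\\
|\partial^\beta\tilde h(\tau,\cdot,v)|_{m,\tau}&\lesssim(\tau/\eps)^{C/n}\delta_1\jp v^{-n}.
\end{align*}
\end{lemma}
\begin{proof}
For the first bound, interpolate $x\mapsto\phi(\tau,\tau x)$ between \eqref{adm} and Lemma \ref{lem_smooth}. Here $\theta\le C/n$. The second bound then follows from Lemma \ref{lem_tame}. For the third, fix $r\le\tau$ and $y\in P$, and consider
\[
(z,v')\mapsto r^{m/2}S^P_r[\tilde h(\tau,\cdot+z,v')](y)
\]
on the unit ball around $(0,v)$. Its $C^{n-3}$ norm is $O(\delta_1\jp v^{-n})$ by ({\bf B2}). Its $C^{5n/4}$ norm is $O(\tau^C\jp v^{-n})$ by Lemma \ref{lem_smooth}. Interpolate, again with $\theta\le C/n$.
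\end{proof}

\subsection{Dependence on distant parts of the input}

\begin{lemma}\label{lem_loc}
Let $g,g'\in\Omega_\tau$ agree on $B(x_0,D)$, where $D\ge\tau$. Let primes denote the solution with input $g'$. For $1\le|\beta|\le n+1$ and all $v$,
\begin{align*}
|\partial^\beta(h-h')(\tau,x_0,v)|&\lesssim\tau^C\jp v^{-2n}(\tau/D)^{n/30},\\
|\partial^\beta(\Phi-\Phi')(\tau,x_0,v)|&\lesssim\tau^C\jp v^{n}(\tau/D)^{n/30}.
\end{align*}
\end{lemma}
\begin{proof}
By Lemma \ref{lem_smooth} we may assume $D\ge100\tau$. Let $\varrho=\int(f-f')\rd v$. It is bounded, and $\nabla(\phi-\phi')=\nabla W*\varrho$. By Lemma \ref{lem_diff},
\[
\varrho=\cR\big(e+T[b-\nabla\mu]\varrho\big).
\]
Lemmas \ref{lem_res} and \ref{lem_main} and \eqref{small} give $\|\varrho\|_\cX\lesssim\log(2\tau)\|e\|_\cX$. We have $|e|\lesssim1$ everywhere. On $B(x_0,D/2)$ only velocities with $\jp v\gtrsim D/\tau$ contribute to $e$, so there $|e|\lesssim(\tau/D)^{3n-3}$. Hence
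\[
\|\varrho\|_\cX\lesssim\tau^C(\tau/D)^{n/2-2}.
\]
The kernel $\nabla W$ lies in $L^{4/3}$ and decays exponentially, and $|\varrho|\lesssim1$. So
\[
|\nabla W*\varrho(s,x)|\lesssim\varpi(x)^{-1/2}\|\varpi^{1/2}\varrho(s)\|_{L^4}\lesssim\varpi(x)^{-1/2}\|\varpi\varrho(s)\|_{L^2}^{1/2}.
\]

Integrate the equation for $f-f'$ along the characteristic of $\phi'$ that reaches $(x_0+\tau v,v)$ at time $\tau$. It stays within $O(\tau\jp v)$ of $x_0$, and $|\nabla_vf|\lesssim\tau\jp v^{-3n}$ along it. The initial difference is $O(\jp v^{-3n})$, and it vanishes unless $\jp v\gtrsim D/\tau$. We obtain
\begin{equation}\label{loc0}
|(h-h')(\tau,y,v)|\lesssim\tau^C\jp v^{-2n}(\tau/D)^{n/5}
\end{equation}
at $y=x_0$. Moving the center and halving $D$ gives \eqref{loc0} for all $y\in B(x_0,D/2)$.

Since $\varrho(\tau,x)=\int(h-h')(\tau,x-\tau v,v)\rd v$, it follows that $|\varrho(\tau)|\lesssim\tau^C(\tau/D)^{n/5}$ on $B(x_0,D/4)$. The same bound holds for $\nabla(\phi-\phi')(\tau)$ on $B(x_0,D/8)$. If $|y-x_0|\le1$ and $y+\tau v$ is outside this ball, then $\jp v\gtrsim D/\tau$. Therefore, for $|y-x_0|\le1$ and all $v$,
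\begin{equation}\label{loc1}
|\nabla_{y,v}(\Phi-\Phi')(\tau,y,v)|\lesssim\tau^C\jp v^n(\tau/D)^{n/5}.
\end{equation}
Interpolate \eqref{loc0} and \eqref{loc1} with Lemma \ref{lem_smooth}. For large $n$ we have $1-\theta\ge1/6$, which gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm}: closing the bootstrap}

Let $\cN=\{\Phi,\tilde h\}$. Since $\nabla_y\Phi$ has mean zero, \eqref{heq} gives
\begin{equation}\label{dec}
\tilde h(t)=\tilde h(1)+\int_1^t\tilde\cN(s)\rd s+\int_1^t\nabla\phi(s,y+sv)\cdot\nabla_v(\mu+\bar h(s))\rd s .
\end{equation}
We control the three terms with the random variables
\begin{align*}
Y_0&=\one_{({\bf B0})}\sum_{|\alpha|\le n}\tn{\partial^\alpha\tilde h(1)},\\
Y_1&=\int_1^{L+1}\one_{\Omega_s}\sum_{|\alpha|\le n}\tn{\partial^\alpha\tilde\cN(s)}\rd s,\\
Y_2&=\int_1^{L+1}\one_{\Omega_s}\sum_{j\le n-3}s^j|\nabla^{j+1}\phi(s)|_{2,2L}\rd s .
\end{align*}

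\subsection{The probabilistic estimate}

\begin{lemma}\label{lem_Y}
In $L^p(\PP)$ we have
\[
\|Y_0\|_{L^p}\lesssim\eps p^{3/2},\qquad\|Y_1\|_{L^p}\lesssim\sqrt p\,\eps^{-C/n}\delta_1^2,\qquad\|Y_2\|_{L^p}\lesssim\sqrt p\,\eps^{-C/n}\delta .
\]
\end{lemma}
\begin{proof}
We start with $Y_1$. Fix $s$, $v$ and $m$. The function $\partial^\alpha\cN(s,\cdot,v)$ is a sum of terms $\partial^\gamma\Phi\,\partial^\beta\tilde h$ with $1\le|\beta|,|\gamma|\le n+1$. The average $\bar h$ depends on the whole input, so we first freeze it. Let $c_0$ be $\partial^\beta\bar h(s,v)$, rounded toward zero to a multiple of $\eps^2L^{-2}\jp v^{-n}$. By Lemma \ref{lem_int}, $|c_0|\lesssim\jp v^{-3n}$, so $c_0$ takes $O(L^2/\eps^2)$ values. Its level sets partition $\Omega_s$ into translation invariant sets.

On one such set $\Omega$, consider $u=\partial^\gamma\Phi\,(\partial^\beta h-c_0)$. By Lemmas \ref{lem_norm} and \ref{lem_int},
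\[
|u|_{m,s}+|u-\partial^\gamma\Phi\,\partial^\beta\tilde h|_{m,2L}\lesssim M:=(s/\eps)^{C/n}\delta_1^2s^{-3/2}\jp v^{-n}.
\]
If $g,g'\in\Omega$ agree on $B(y,D)$ with $D\ge s$, then Lemma \ref{lem_loc} gives
\[
|u(y;g)-u(y;g')|\lesssim s^C\jp v^{-2n}(s/D)^{n/30}.
\]
This is $O(Ms^{-m/2}(D_0/D)^4)$ for $D\ge D_0:=s(s/\eps)^{C/n}$, if the last constant $C$ is large enough. So Lemma \ref{lem_conc} applies on $\Omega$. We add the $p$-th powers over the sets of the partition. By \eqref{small}, the $p$-th root of their number is bounded. Thus for each fixed choice of $m,P,y,r,v$,
\begin{equation}\label{point}
\big\|\one_{\Omega_s}\jp v^nr^{m/2}S^P_r\partial^\alpha\tilde\cN(s,y,v)\big\|_{L^p}\lesssim\sqrt p\,(s/\eps)^{C/n}\delta_1^2s^{-3/2}.
\end{equation}

Next we take the supremum over these parameters. On $\Omega_s$ we have $\|\partial^\alpha\tilde\cN(s)\|_{C^1_*}\lesssim1$, by Lemma \ref{lem_int}. So the quantity inside the norm in \eqref{point} is $O(r^{m/2}\jp v^{-2n})$. It is $O(\eps^2/L)$ unless $r\ge(\eps/L)^C$ and $|v|\le(L/\eps)^C$. In that range it is Lipschitz in $r$, $v$, $y\in\T_L^3$ and the direction of $P$, with constant $O((L/\eps)^C)$. Up to an error $O(\eps^2/L)$, the supremum is therefore a maximum over a deterministic set of $O((L/\eps)^C)$ points. By \eqref{small}, this maximum costs only a bounded factor in $L^p$. Integrating in $s$ by Minkowski's inequality gives the bound for $Y_1$, since $C/n<1/4$.

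For $Y_2$, apply Lemma \ref{lem_conc} on $\Omega_s$ with $m=2$ to the components of $u=s^j\nabla^{j+1}\phi(s)$. These are derivatives of $\Phi$ at $v=0$, and they have mean zero. We may take $M\sim\delta s^{-3/2}$, because $\|u\|_{L^\infty}\lesssim\delta s^{-5/2}$, and $D_0$ as above.

For $Y_0$, apply Lemma \ref{lem_conc} on the set defined by ({\bf B0}) to $u(y)=(\partial^\alpha h)(1,y-v,v)$. This is a combination of derivatives of $\eps g$ at $(y,v)$, so we may take $s=D_0=1$ and $M\sim\eps p\jp v^{-n}$. In both cases the suprema are treated as before.
\end{proof}

By ({\bf A2}) and ({\bf A4}), the probability that ({\bf B0}) fails is at most $16L^3e^{-p}$. By Markov's inequality, $\PP(Y_i>e\|Y_i\|_{L^p})\le e^{-p}$. We take $n_0$ so large that $C/n\le1/20$ in Lemmas \ref{lem_int} and \ref{lem_Y}. Then, outside an event of probability at most $\exp(-\eps^{-1/20})$, ({\bf B0}) holds and
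\begin{equation}\label{Ybound}
Y_0\lesssim\eps^{37/40},\qquad Y_1\lesssim\eps^{3/2},\qquad Y_2\lesssim\eps^{33/40}.
\end{equation}

\subsection{The continuation argument}

Fix an input satisfying ({\bf B0}) and \eqref{Ybound}, and suppose that $g\in\Omega_\tau$. For any $u(t,y,v)$ of spatial mean zero,
\begin{equation}\label{dens}
\Big\|\int u(t,x-tv,v)\rd v\Big\|_{n,\tau}\lesssim\sup_{t\le\tau}\sum_{|\alpha|\le n}\tn{\partial^\alpha u(t)} .
\end{equation}
Indeed, $\Delta_\kappa u=0$ for $\kappa<1/L$. For the other $\kappa$ we have $\|\Delta_\kappa u\|_{L^\infty}\lesssim\kappa^{3/2}|u|_{3,2L}$, and \eqref{gal} supplies the factor $\jp{\kappa t}^{-n}$.

By \eqref{rholin} and \eqref{dec},
\[
\rho-\rho_{\rm lin}=\cR\Big(\int\!\!\int_1^t\tilde\cN(s,x-tv,v)\rd s\rd v+T[\nabla_v\bar h]\rho\Big).
\]
The operator $T[\nabla_v\bar h]$ commutes with $\Delta_\kappa$. Integrating by parts $n$ times in $v$ gives
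\[
\|\Delta_\kappa T[\nabla_v\bar h]\rho(t)\|_{L^\infty}\lesssim\int_1^t\kappa\jp{\kappa(t-s)}^{-n}\|h(s)\|_{C_*^{n+1}}\|\Delta_\kappa\rho(s)\|_{L^\infty}\rd s .
\]
Using \eqref{conv}, \eqref{dens} and Lemmas \ref{lem_res} and \ref{lem_int}, we conclude that
\begin{equation}\label{final1}
\|\rho_{\rm lin}\|_{n,\tau}\lesssim Y_0,\qquad\|\rho-\rho_{\rm lin}\|_{n,\tau}\lesssim Y_1+\eps^{-C/n}\delta^2\lesssim\eps^{3/2}.
\end{equation}
Thus $\|\rho\|_{n,\tau}\lesssim\eps^{37/40}$. For small $\eps$, ({\bf B1}) holds with $\delta/2$.

Now apply $\partial^\alpha$ to \eqref{dec}, with $|\alpha|\le n-3$. In the norm $\tn\cdot$, the first two terms are bounded by $Y_0+Y_1$. The third is a sum of time integrals of $s^j\nabla^{j+1}\phi(s,y+sv)$, with $j\le n-3$, multiplied by functions of $(s,v)$ of size $O(\jp v^{-n})$. For $m=2$ these contribute $O(Y_2)$. For $m=3$ we use ({\bf B1}):
\[
r^{3/2}\int_1^ts^j\|S_r^{\R^3}\nabla^{j+1}\phi(s)\|_{L^\infty}\rd s\lesssim\delta r^{3/2}\sum_{\kappa\le4/r}\kappa^{3/2}\int_0^\infty\kappa\jp{\kappa s}^{-3}\rd s\lesssim\delta .
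\]
Hence $\tn{\partial^\alpha\tilde h(t)}\lesssim\eps^{33/40}$. For small $\eps$, ({\bf B2}) holds with $\delta_1/2$.

At $\tau=1$, ({\bf B1}) and ({\bf B2}) follow directly from the bound on $Y_0$ and \eqref{dens}. The quantities in ({\bf B1}) and ({\bf B2}) are continuous in time, and ({\bf B1}) allows the solution to be continued. So the set of $\tau\in[1,L+1]$ with $g\in\Omega_\tau$ is nonempty, open and closed. Therefore $g\in\Omega_{L+1}$. Now \eqref{main1} and \eqref{main2} follow from ({\bf B1}), \eqref{final1} and \eqref{sumk}, after shifting time back. \qed

\section{Proof of Corollary \ref{cor}}

(i) We keep the shifted time. The profile in the statement differs from $\mu+h$ by the fixed change of variables $x=y+v$. By \eqref{heq} and Lemma \ref{lem_tame}, $\|\partial_th\|_{C_*^{n-4}}\lesssim\delta t^{-3/2}$. Integrating in time gives the first bound.

Averaging \eqref{heq} in $y$ and integrating by parts gives
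\[
\partial_t\bar h=\overline{\nabla_y\Phi\cdot\nabla_v\tilde h+(\nabla_y\cdot\nabla_v\Phi)\,\tilde h}.
\]
Both coefficients contain a $y$-derivative, so they are $O(\delta t^{-5/2})$. By Lemma \ref{lem_norm} with $m=3$ and $R=t$, and by ({\bf B2}), we get $|\partial_t\bar h|\lesssim\delta\delta_1t^{-4}$. This gives the second bound.

(ii) We return to the original time, and let constants depend also on $g_0$ and $\Gamma$. The variable $\rho_{\rm lin}(t,x)$ is a centered Gaussian with variance
\[
\eps^2L^{-3}\sum_{k\in(2\pi/L)\mathbb Z^3\setminus\{0\}}\hat\Gamma(k)|a(t,k)|^2,
\]
where $a$ solves
\[
a(t,k)=\hat g_0(kt)+\int_0^t\hat K(t-s,k)a(s,k)\rd s .
\]
All terms of the sum are nonnegative. Since $|\hat K(t,k)|\lesssim|k|^2t$, we have $a(t,k)=\hat g_0(0)+O(|k|t)$ for $|k|t\le1$. So there is $c_1>0$ such that $\hat\Gamma(k)|a(t,k)|^2\gtrsim1$ for $t\ge1$ and $|k|\le c_1/t$. If $t\le cL$ with $c$ small, the number of such lattice points is $\gtrsim(L/t)^3$. Hence the variance is $\gtrsim\eps^2t^{-3}$. For $c$ small, it follows that $|\rho_{\rm lin}(t,x)|\ge c^{1/4}\eps t^{-3/2}$ with probability at least $3/4$. When $\eps\le c$, the error in \eqref{main2} is at most $C_0c^{1/2}\eps t^{-3/2}$, and the claim follows. \qed

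\section{Conclusion}

We proved that statistically homogeneous random perturbations of a Penrose-stable equilibrium undergo nonlinear Landau damping for the three-dimensional screened VP equation. Neither localization nor Gevrey regularity is needed, and the size of the box and the length of the time interval can be exponentially large in a power of $1/\eps$.

The result is not global in time, and it uses the screening. The following questions remain open.
\begin{enumerate}
\item What happens when $L\to\infty$ with $\eps$ fixed? In a large enough box the noise imitates a plane wave over some large regions. The bootstrap assumptions fail there, and these rare regions would have to be controlled by other means.
\item Is there an analogue for the Coulomb interaction? The Penrose condition then degenerates at long wavelengths, and the noise excites weakly damped Langmuir waves.
\item Do random inputs produce strong echoes in two dimensions? In dimension $d$ the averages over hyperplanes have size $\eps t^{-(d-1)/2}$, which suggests an amplification $\eps t^{(3-d)/2}$. For $d=2$ this becomes large at times of order $\eps^{-2}$.
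\end{enumerate}

\end{document}
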